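\documentclass[a4paper,11pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\dih}{\mathbb{D}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\sol}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
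\DeclarePairedDelimiter\nm{\lVert}{\rVert}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Free boundary minimal surfaces of every topological type in toroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every round toroid, mean convex or not, contains infinitely many
embedded free boundary minimal M\"obius bands or annuli with any prescribed
number of half-twists. This proves two conjectures of Schulz. We also show that
every compact connected surface with boundary, orientable or not, embeds in every
such toroid as a free boundary minimal surface. Except for the disc, the number of
realisations grows at least exponentially with the area. The surfaces are obtained
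by joining a large number of meridian discs with half-catenoidal necks.
\end{abstract}

\section{Introduction}

Which compact surfaces occur as embedded free boundary minimal surfaces in a given
compact three-manifold $M$? The term refers to properly embedded surfaces which have
zero mean curvature and are orthogonal to $\partial M$. For the Euclidean unit ball,
Karpukhin, Kusner, McGrath and Stern \cite{KKMS} proved that all orientable surfaces
with boundary occur, and nonorientable ones are excluded by topology. In more general
convex balls, discs and annuli have recently been produced in \cite{SSWZ,KoShao}.
Solid tori, which Courant \cite{Courant} singled out in 1940, are the simplest domains
in $\R^3$ with room for nonorientable surfaces. This article answers the question for
all solid tori of revolution with circular cross-section.

Let $\B^2\subset\mathbb C$ be the closed unit disc, let $\rho>1$ and put
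$f(z)=\rho+\re z$. The map $(z,\theta)\mapsto(f\cos\theta,f\sin\theta,\im z)$
identifies
\[
M^\rho=\B^2\times(\R/2\pi\Z),\qquad g=\abs{dz}^2+f^2\,d\theta^2,
\]
with the toroid in $\R^3$ of radii $\rho$ and $1$. Its boundary is strictly mean convex
exactly when $\rho>2$. We call the circles $\{z=1\}$ and $\{z=-1\}$ the \emph{outer} and
the \emph{inner equator}, and the discs $\{\theta=\text{const}\}$ \emph{slices}.
For an integer $n\geq1$, the dihedral group $\dih_n$ is generated by
$(z,\theta)\mapsto(z,\theta+2\pi/n)$ and $(z,\theta)\mapsto(\bar z,-\theta)$.
It contains the half-turns about the segments
\[
\xi_k=[-1,1]\times\{\pi k/n\},\qquad k\in\{0,\dots,2n-1\}.
\]
An annulus or M\"obius band in $M^\rho$ has \emph{$n$ half-twists} if its boundary can be
oriented so that $\theta$ and $\arg z$ increase along it by a total of $4\pi$ and $2\pi n$
respectively. The model is the helicoidal band $\{z\in e^{\ii n\theta/2}\R\}$.

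Using equivariant min-max theory, Schulz \cite[Theorem~1.1]{Schulz} constructed, for
$\rho>2$ and $n\geq5(\rho+1)/2$, one $\dih_n$-equivariant free boundary minimal M\"obius
band or annulus with area between $n\pi$ and $2n\pi$ which contains $\xi_k$ for even $k$ and
crosses it orthogonally for odd $k$. In \cite[Section~6]{Schulz} he conjectured that such
surfaces, without the upper area bound, exist for every $n\geq1$. He also conjectured that
for each $n\geq0$ there are infinitely many solutions with $n$ half-twists, and suggested
that uniqueness fails even when the full symmetry group is prescribed. We prove these
statements, and we do not need mean convexity.

\begin{theorem}\label{thm:twist}
For every $\rho>1$ there is $N_0$ with the following property. For every integer $n\geq1$
and every odd multiple $N\geq\max\{N_0,3n\}$ of $n$, the toroid $M^\rho$ contains an embedded
free boundary minimal surface $\sol_{n,N}$ such that:
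\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $\sol_{n,N}$ contains $\xi_k$ for even $k$, and for odd $k$ it meets $\xi_k$
orthogonally in exactly one point.
\item $\sol_{n,N}$ is a M\"obius band for odd $n$ and an annulus for even $n$, and it has
$n$ half-twists.
\item The group of isometries of $M^\rho$ preserving $\sol_{n,N}$ is exactly $\dih_n$.
\item $\abs{\area(\sol_{n,N})-N\pi}<1$.
\end{enumerate}
Moreover, for every even $N\geq N_0$ there is an embedded free boundary minimal annulus in
$M^\rho$ with no half-twist whose area differs from $N\pi$ by less than $1$.
\end{theorem}

The bound $2n\pi$ on the area cannot be kept for all $n$; see Remark~\ref{rem:area}.
Our second result removes the restriction to annuli and M\"obius bands.

\begin{theorem}\label{thm:top}
Let $\rho>1$ and let $S$ be a compact connected surface with nonempty boundary, orientable
or not. Then $M^\rho$ contains an embedded free boundary minimal surface diffeomorphic to $S$.
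If $S$ is a disc, this surface must be a slice. Otherwise, for all sufficiently large $A$,
there are at least $e^{A/30}$ such surfaces of area at most $A$, no two of which are related
by an isometry of $M^\rho$.
\end{theorem}

The statement about discs is due to Schulz \cite[Corollary~4.2]{Schulz}.
Theorem~\ref{thm:top} contrasts with the compactness theorem of Fraser and Li \cite{FraserLi}
for surfaces of fixed topology in strictly convex domains. Carlotto and Franz
\cite{CarlottoFranz} constructed special metrics with mean convex boundary in which the area
is unbounded for a fixed topology. Here this happens in one Euclidean domain for every
topological type but the disc. Bernstein and Ketover \cite[Question~8.8]{BK} have asked for a
classification of minimal M\"obius bands and annuli in the product solid torus. Our results
show that in toroids any such classification must accommodate very many examples.

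The proof is a gluing construction. The idea of joining slices by single half-catenoidal
necks was proposed in \cite[Section~6]{Schulz} on the basis of simulations. Such necks were
used in the unit ball in \cite{FPZ,KW,CSW}, where the number of discs is fixed and the number
of necks and the symmetry group are large. In our setting the number $N$ of discs is large,
each disc carries at most four necks, and no symmetry is assumed. We follow Kapouleas
\cite{Kapouleas} in first solving the equation up to a finite-dimensional error and then
removing that error by balancing. The logarithmic interaction between necks is the one found
by Traizet \cite{Traizet}, and finite configurations of necks were concatenated into long
chains by Morabito and Traizet \cite{MT}; see also \cite{ChenTraizet}.

The mechanism specific to toroids is the following. The variation of $f$ exerts a force on a
neck of size $\eps$ which is larger, by a factor $\log(1/\eps)$, than its interaction with
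necks at unit distance. The necks must therefore lie near the two equators, where they form
clusters of diameter about $(\log(1/\eps))^{-1/2}$. Different clusters decouple, so they can be
combined freely. In Section~\ref{sec:blocks} we exhibit balanced clusters which create a
half-twist, a boundary component or a handle. Sections~\ref{sec:construction}
and~\ref{sec:balancing} contain the analysis. To make it uniform in $N$, we treat every disc and
every neck only up to translation in $\theta$ and fit the pieces together at the very end.
Both theorems are proved in Section~\ref{sec:topology}.

\section{Balanced blocks}\label{sec:blocks}

A \emph{layer} consists of one or two necks, which will join two consecutive discs. A neck $i$
in a layer of $m$ necks has \emph{weight} $\bar q_i=1/m$. A \emph{block} is an ordered list of
layers together with an open convex set, its \emph{chamber}, of admissible positions
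$t=(t_i)$, where $t_i\in\R$ for each neck. We use the following blocks. Vertical bars separate
the layers, which are listed from bottom to top.
\[
\begin{array}{l|l|l}
\text{block}&\text{positions}&\text{chamber}\\\hline
\mathsf O,\ \mathsf I&(a)&a\in\R\\
\mathsf T_\pm&(a\mid b)&\pm(a-b)>0\\
\mathsf C&(b_1,b_2\mid c)&b_1<c<b_2\\
\mathsf A&(a\mid b_1,b_2\mid c)&b_1<a<b_2,\quad b_1<c<b_2\\
\mathsf H&(a\mid b_1,b_2\mid c_1,c_2\mid d)&b_1<a<b_2,\quad b_1<c_1<b_2<c_2,\quad c_1<d<c_2
\end{array}
\]
The block $\mathsf O$ will be placed at the outer equator and all others at the inner equator.
For distinct necks $i,k$ of a block $B$, put $c_{ik}=2$ if they are in the same layer,
$c_{ik}=-1$ if they are in consecutive layers, and $c_{ik}=0$ otherwise. Omitting the terms with
$c_{ik}=0$, we define
\begin{equation}\label{eq:energy}
E_B(t)=\frac12\sum_i\bar q_i^2t_i^2+\sum_{i<k}c_{ik}\bar q_i\bar q_k\log\abs{t_i-t_k}.
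\end{equation}

\begin{lemma}\label{lem:blocks}
For each block $B$, the function $E_B$ has a unique critical point $\bar t$ in the chamber, and its
Hessian there is positive definite.
\end{lemma}

\begin{proof}
Write $e(x,y)=\frac14\log\bigl(\frac1{x^2y}+\frac1{xy^2}\bigr)=\frac14\log(x+y)-\frac12\log(xy)$.
The second sum in \eqref{eq:energy} is empty for $\mathsf O$ and $\mathsf I$, and for the other
blocks it equals
\begin{align*}
\mathsf T_\pm:&\quad\log\tfrac1{\abs{a-b}},\\
\mathsf C:&\quad\tfrac12\log\bigl(\tfrac1{c-b_1}+\tfrac1{b_2-c}\bigr),\\
\mathsf A:&\quad e(a-b_1,b_2-a)+e(c-b_1,b_2-c),\\
\mathsf H:&\quad e(a-b_1,b_2-a)+e(d-c_1,c_2-d)
+\tfrac14\log\bigl(\tfrac1{(c_1-b_1)(c_2-b_2)}+\tfrac1{(b_2-c_1)(c_2-b_1)}\bigr).
\end{align*}
The reciprocal of a product of positive affine functions is log-convex, and sums of log-convex
functions are log-convex. Hence every term above is convex on the chamber, and
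$D^2E_B\geq\operatorname{diag}(\bar q_i^2)$. Every term is at least $-C\log(2+\abs t)$, and at each
boundary point of the chamber at least one term tends to $+\infty$. Thus $E_B$ attains its minimum,
and strict convexity gives uniqueness.
\end{proof}

A \emph{word} is a cyclic sequence $\mathsf OB_1\mathsf OB_2\cdots\mathsf OB_l$ of blocks with
$B_1,\dots,B_l\neq\mathsf O$. We label its layers in order by $j\in\Z/N\Z$ and denote by $m_j$ the
number of necks in layer $j$. We put $\phi_j^*=0$ and $\rho_j=\rho+1$ if layer $j$ is an
$\mathsf O$, and $\phi_j^*=\pi$ and $\rho_j=\rho-1$ otherwise.

There will be $N$ discs, called \emph{sheets}, and a neck $i$ in layer $j$ will join sheet $j$ to
sheet $j+1$. We set $e_{ij}=-1$ and $e_{i,j+1}=+1$. Two necks attached to the same sheet near the
same equator belong to the same block. For two necks of a block,
\begin{equation}\label{eq:cik}
c_{ik}=\sum_je_{ij}e_{kj},
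\end{equation}
where the sum runs over the sheets to which both are attached.

\section{Construction of disc stackings}\label{sec:construction}

Fix $\rho>1$ and a word with $N$ layers. Throughout, $N$ is assumed large. All constants, including
the lower bound on $N$, depend on $\rho$ but \emph{not on the word}. Define $\eps<1/e$ and
$\ell=\log(1/\eps)$ by
\begin{equation}\label{eq:eps}
\sum_j\omega_j=1,\qquad\omega_j\coloneqq\frac{\eps\ell}{\pi m_j\rho_j^2}.
\end{equation}
Then $\eps\ell$ is comparable to $1/N$. We write $a\lesssim b$ if $a\leq C_\gamma\eps^{-\gamma}b$ for
every $\gamma>0$. We also fix a smooth function $\chi\colon[0,\infty)\to[0,1]$ which equals $1$ on
$[0,1]$ and $0$ on $[2,\infty)$.

\paragraph{Parameters.}
Each neck $i$ has two parameters $t_i$ and $q_i$, which range over
\[
\cK=\bigl\{(t,q):\abs{t_i-\bar t_i}\leq\ell^{-1/5},\ \abs{q_i-\bar q_i}\leq\ell^{-1/2}
\text{ for all }i\bigr\}.
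\]
For a neck $i$ in layer $j$ we put
\[
\phi_i=\phi_j^*+t_i\sqrt{\frac{\rho_j}{2\ell}},\quad p_i=e^{\ii\phi_i},\quad f_i=f(p_i),\quad
\tau_i=\eps q_i,\quad a_i=\frac{\tau_i}{f_i}.
\]
Note that $f_i=\rho_j+O(1/\ell)$. Since there are only finitely many blocks, we may fix $\delta_0>0$ such
that any two points $p_i$ attached to the same sheet are at distance at least $4\delta$, where
$\delta=\delta_0\ell^{-1/2}$. We shall also use the smaller scales $\sigma=\eps^{2/3}$ and
$\sigma'=\eps^{5/6}$.

\paragraph{Necks.}
Near $p_i$ we use coordinates $(\zeta,y)$ defined by $z=p_ie^{\ii\zeta}$ and $y=f_i\theta$, and we
write $\zeta_i$ when the neck needs to be named. Then $\im\zeta\geq0$ and
\begin{equation}\label{eq:metric}
g=e^{-2\im\zeta}\abs{d\zeta}^2+(f/f_i)^2\,dy^2 .
\end{equation}
In these coordinates consider the half-catenoid, its Euclidean unit normal, and a transverse field:
\begin{gather*}
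X_i(s,\varphi)=a_i(\cosh s\,e^{\ii\varphi},s),\qquad
\nu=(-\sech s\,e^{\ii\varphi},\tanh s),\qquad(s,\varphi)\in\R\times[0,\pi],\\
V=f_i\bigl(\chi(\abs s)\,\nu+(1-\chi(\abs s))\sgn(s)\,\partial_y\bigr).
\end{gather*}
Thus $V=\sgn(s)\partial_\theta$ for $\abs s\geq2$. The Euclidean product $\psi=\langle V,\nu\rangle$ is an
even function of $s$ which is bounded between positive constants and has bounded derivatives. The
\emph{core} of the neck is the parameter domain $K_i=[-3,3]\times[0,\pi]$.

\paragraph{Sheets.}
The graph $\theta=U(z)$ is orthogonal to $\partial M^\rho$ if and only if $U$ satisfies the Neumann
condition on $\partial\B^2$. Its mean curvature vector $\vec H$ satisfies
\begin{equation}\label{eq:graph}
g(\vec H,\partial_\theta)\,d\!\area=\dv\Bigl(\frac{f^2\nabla U}{W}\Bigr)dA,\qquad
W=\sqrt{1+f^2\abs{\nabla U}^2},
\end{equation}
where $dA$ is Lebesgue measure on $\B^2$. The linearisation at $U=0$ is $\Delta_fu=\dv(f^2\nabla u)$.

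Fix a smooth radial function $\beta$, supported in $\{\abs z<1/2\}$, with $\int\beta\,dA=1$. For
$h\in L^\kappa(\B^2)$ with $1<\kappa<2$, let $u=\cS h$ solve the Neumann problem
$\Delta_fu=h-(\int h\,dA)\beta$ with $\int\beta u\,dA=0$. The $W^{2,\kappa}$ estimate \cite{ADN} and the
Sobolev embedding give
\begin{equation}\label{eq:sobolev}
\nm{\cS h}_{C^{0,\gamma}(\B^2)}\leq C_\gamma\nm h_{L^\kappa(\B^2)},\qquad\gamma=2-2/\kappa .
\end{equation}
For $p\in\partial\B^2$, the function $\Lambda_p=\log\abs{z-p}-\abs z^2/4$ satisfies the Neumann condition
away from $p$, and the pointwise expression $\Delta_f\Lambda_p$ is $O(\abs{z-p}^{-1})$. Put
$G_p=f(p)^{-2}(\Lambda_p-\cS\Delta_f\Lambda_p)$. Away from $p$ this function satisfies the Neumann
condition, and $\Delta_fG_p$ is a multiple of $\beta$. By \eqref{eq:sobolev} with $\gamma=1/2$ and
Schauder estimates at each scale,
\begin{equation}\label{eq:green}
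G_p=\frac{\log\abs{z-p}}{f(p)^2}+R_p,\qquad\abs{R_p}\leq C,\qquad
\abs{\nabla^k(R_p-R_p(p))}\leq C_k\abs{z-p}^{\frac12-k}
\end{equation}
for all $k\geq0$.

In what follows, $i$ runs over the necks attached to sheet $j$. Let
\[
D_j=\B^2\setminus\bigcup_i\{\abs{\zeta_i}<a_i\cosh2\},\qquad r(z)=\min_i\abs{z-p_i},\qquad
\Gamma_j=\sum_ie_{ij}\tau_iG_{p_i}.
\]
Let $b_{ij}$ be the limit of $\Gamma_j-e_{ij}\tau_if_i^{-2}\log(2\abs{\zeta_i}/a_i)$ at $p_i$. The graph of
\[
C_{ij}=b_{ij}+e_{ij}\tau_if_i^{-2}\arcosh(\abs{\zeta_i}/a_i)
\]
is a translate of the end $\{e_{ij}s>0\}$ of $X_i$. We define $U_j$ on $D_j$ by
\[
U_j=\Gamma_j+\sum_i\chi(\abs{\zeta_i}/\sigma)(C_{ij}-\Gamma_j).
\]
It satisfies the Neumann condition on $\partial\B^2$. We write $u=O_*(b)$ if
$\abs{\nabla^ku}\leq C_kb\,r^{-k}$ for all $k\geq0$. By \eqref{eq:green} and
$\arcosh x=\log2x+O(x^{-2})$, each of $\Gamma_j$, $C_{ij}$ and $U_j$ has the form
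\begin{equation}\label{eq:expansion}
b_{ij}+e_{ij}\tau_if_i^{-2}\log\frac{2\abs{\zeta_i}}{a_i}
+O_*\Bigl(\eps\Bigl(r^{1/2}+\frac r\delta+\frac{\eps^2}{r^2}\Bigr)\Bigr)
\quad\text{on }D_j\cap\{\abs{\zeta_i}\leq\delta\}.
\end{equation}
In particular $C_{ij}-\Gamma_j=O_*(\eps^{4/3})$ for $\sigma\leq\abs{\zeta_i}\leq2\sigma$. On all of $D_j$ we
have $\abs{\nabla^kU_j}\leq C_k\eps r^{-k}$ for $k\geq1$. Moreover
\begin{equation}\label{eq:heights}
b_{ij}=-e_{ij}\tau_if_i^{-2}\ell+O(\eps\log\ell),\qquad
U_j=e_{ij}\tau_if_i^{-2}\log r+O(\eps\log\ell),
\end{equation}
where in the second formula $p_i$ is the point nearest to $z$.

\paragraph{Perturbations.}
We identify the part $\{e_{ij}s\geq2,\ \abs{\zeta_i}\leq\delta\}$ of neck $i$ with a subset of $D_j$ by
$\zeta_i=a_i\cosh s\,e^{\ii\varphi}$. The part $\{2\leq e_{ij}s\leq3\}$ is the \emph{overlap} of $K_i$
and $D_j$.

Fix $\alpha\in(0,1)$. On $K_i$ we use H\"older norms in the coordinates $(s,\varphi)$. On $D_j$ we use
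scale-invariant norms: we take the supremum over $z$ of the H\"older norm on the disc of radius
$r(z)/10$ about $z$, rescaled to unit size. The norm of a density $h\,dA$ on $D_j$ is that of $r^2h$.
The two kinds of norm are uniformly equivalent on the identified regions. The norm of a tuple is the
maximum of the norms of its entries.

Let $\cX$ be the space of tuples $w=(v_i,u_j)$ with $v_i\in C^{2,\alpha}(K_i)$ and
$u_j\in C^{2,\alpha}(D_j)$ such that
\begin{itemize}[nosep]
\item $\partial_\varphi v_i=0$ for $\varphi\in\{0,\pi\}$, and $u_j$ satisfies the Neumann condition on
$\partial\B^2$;
\item $u_j-e_{ij}v_i$ is \emph{constant} on each overlap.
\end{itemize}
Let $\cY$ be the space of tuples $h=(h_i,h_j)$ of $C^{0,\alpha}$ densities on the $K_i$ and the $D_j$ with
$h_j=e_{ij}h_i$ on each overlap. A function or density on the strip $\R\times[0,\pi]$ of neck $i$ is
transferred to the adjacent sheets by multiplication with $e_{ij}$.

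If $\nm w\leq c\eps$ with $c$ small, then $w$ determines the surfaces $X_i+v_iV$ over $K_i$ and the graphs
of $U_j+u_j$ over $D_j$. We call them the \emph{pieces}. On each overlap the two pieces differ by a
translation in $\theta$. All pieces are orthogonal to $\partial M^\rho$. For a core this holds because, at
$\varphi\in\{0,\pi\}$, the vector $\partial_\varphi(X_i+v_iV)$ is a nonzero multiple of
$\partial/\partial\im\zeta$, which is normal to $\partial M^\rho$ by \eqref{eq:metric}. Since translations
in $\theta$ are isometries, the densities $g(\vec H,V)\,d\!\area$ on the cores and
$g(\vec H,\partial_\theta)\,d\!\area$ on the sheets define an element $\cH(w)\in\cY$. We write
\[
\cH(w)=\cH(0)+\cL w+\cQ(w),
\]
where $\cL$ is the derivative of $\cH$ at $0$. For the half-catenoid in the Euclidean metric the
corresponding derivative is
\[
\cL_iv=\psi J(\psi v)\,ds\,d\varphi,\qquad J=\partial_s^2+\partial_\varphi^2+2\sech^2s .
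\]
Finally, let $\cZ\subset\cY$ be spanned by the densities
$\eta_i=\chi(\abs s)\cos\varphi\,ds\,d\varphi$ on $K_i$ and $\beta_j=\beta\,dA$ on $D_j$.

\begin{lemma}\label{lem:estimates}
The following hold uniformly on $\cK$.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item $\cH(0)\in h_0+\cZ$ for some $h_0\in\cY$ with $\nm{h_0}\leq C\eps^{4/3}$.
\item $\nm{(\cL-\cL_i)v}\leq C\sigma\nm v$ for $v$ supported in $\{\abs{\zeta_i}\leq2\sigma\}$.
\item On $D_j$ the operator $\cL$ annihilates constants. Locally it differs from $\Delta_f(\cdot)\,dA$
by an operator of norm at most $C\eps^2/r^2$.
\item $\nm{\cQ(w)-\cQ(w')}\leq C\eps^{-1}(\nm w+\nm{w'})\nm{w-w'}$ if $\nm w,\nm{w'}\leq c\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $r=\abs{\zeta_i}$ on the cores, so that $r\geq c\eps$ everywhere. Near a point where $r=r_0$, dilate the
coordinates by $1/r_0$. The metric, the unperturbed piece and the field $V$ (or $\partial_\theta$) are then
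uniformly bounded in every $C^k$, and the field is uniformly transverse to the piece. We have
$\cH(w)=r_0\hat\cH(w/r_0)$, where $\hat\cH$ is a quasilinear second order operator depending smoothly on
these data. This gives (iv).

Where $\abs{\zeta_i}\leq2\sigma$, the dilated metric differs from the Euclidean one by $O(\sigma)$, by
\eqref{eq:metric}. The dilated piece is a catenoid, except for $\sigma\leq\abs{\zeta_i}\leq2\sigma$, where it
differs from one by $O(\eps^{4/3}/\sigma)=O(\sigma)$. This gives (ii), and it gives
$\cH(0)=O(r_0\sigma)=O(\eps^{4/3})$ in this region.

Elsewhere $U_j=\Gamma_j$ and $\Delta_f\Gamma_j\in\R\beta$. The remaining terms in \eqref{eq:graph} are at least
cubic in $U_j$, so their norm is $O(\eps^3/\sigma^2)=O(\eps^{5/3})$. This proves (i). Claim (iii) follows by
differentiating \eqref{eq:graph} and using $\abs{\nabla^kU_j}\leq C_k\eps r^{-k}$.
\end{proof}

\begin{lemma}[Approximate inverse]\label{lem:inverse}
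There are linear maps $P\colon\cY\to\cX$ and $\cR\colon\cY\to\cY$ such that, for all $h\in\cY$,
\[
\cL Ph\in h+\cR h+\cZ,\qquad\nm{Ph}\lesssim\nm h,\qquad\nm{\cR h}\lesssim\eps^{1/12}\nm h .
\]
\end{lemma}

\begin{proof}
Assume $\nm h=1$. We solve first on the necks and then on the sheets.

\emph{Step 1.} For each neck $i$, regard $\chi(\abs{\zeta_i}/\sigma)h$ as a density on $\R\times[0,\pi]$. It is
supported in $\{\abs s\leq\ell/2\}$. Define $\mu_i=O(1)$ and a function $k$ by
\[
\psi k\,ds\,d\varphi=\chi(\abs{\zeta_i}/\sigma)h-\mu_i\eta_i,\qquad
\iint k\sech s\cos\varphi\,ds\,d\varphi=0 .
\]
We solve $J\tilde v=k$ with the Neumann condition. Split $k=k_0(s)+k_1(s)\cos\varphi+k_2$, where $k_2$
contains the modes $\cos m\varphi$ with $m\geq2$.

For the zero mode take the solution with $\tilde v_0(0)=\tilde v_0'(0)=0$. The homogeneous solutions
$\tanh s$ and $s\tanh s-1$ have Wronskian $1$, so $\abs{\tilde v_0}\leq C\ell^2$ for $\abs s\leq\ell$.
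For the first mode take
\[
\tilde v_1(s)=\sech s\int_0^s\cosh^2s'\int_{-\infty}^{s'}k_1(s'')\sech s''\,ds''\,ds'.
\]
By the choice of $\mu_i$ the inner integral is $O(e^{-\abs{s'}})$, so $\abs{\tilde v_1}\leq C$.
On the modes $m\geq2$ we have $\iint(\partial_\varphi v)^2\geq4\iint v^2$, so the quadratic form of $-J$ is at
least $\frac12\iint\abs{\nabla v}^2$. The Lax--Milgram lemma yields a solution $\tilde v_2$ with
$\nm{\tilde v_2}_{L^2}\leq C\ell^{1/2}$.

By Schauder estimates, $\tilde v=\tilde v_0+\tilde v_1\cos\varphi+\tilde v_2$ has $C^{2,\alpha}$ norm at most
$C\ell^2$ on $\{\abs s\leq\ell-1\}$. Let $v^i=\chi(\abs{\zeta_i}/\sigma)\tilde v/\psi$ and
$w'=\sum_iv^i\in\cX$. Then
\[
h'\coloneqq h-\sum_i\mu_i\eta_i-\sum_i\cL_iv^i
\]
vanishes on every $\{\abs{\zeta_i}\leq\sigma\}$, and $\nm{w'}+\nm{h'}\leq C\ell^2$. By
Lemma~\ref{lem:estimates}(ii),
\[
\cL w'=h-h'-\sum_i\mu_i\eta_i+O(\sigma\ell^2).
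\]

\emph{Step 2.} On sheet $j$, regard $h'$ as a function on $\B^2$ by dividing by $dA$ and extending by zero.
Let $\hat u=\cS h'$ and $\lambda_j=\int h'\,dA$. Since $\abs{h'}\leq C\ell^2r^{-2}$ and $h'$ is supported in
$\{r\geq\sigma/2\}$, we have $\abs{\lambda_j}\lesssim1$ and
$\nm{h'}_{L^\kappa}\leq C_\gamma\ell^2\sigma^{-\gamma}$ for $\gamma=2-2/\kappa$. We apply \eqref{eq:sobolev}
twice, with $\gamma$ arbitrarily small and with $\gamma=1/2$, to get
\[
\abs{\hat u}\lesssim1,\qquad\abs{\hat u-\hat u(p_i)}\lesssim(\abs{z-p_i}/\sigma)^{1/2}.
\]
By Schauder estimates, $\hat u$ has scale-invariant $C^{2,\alpha}$ norm $\lesssim1$. Since $\Delta_f\hat u=0$
for $\abs{\zeta_i}\leq\sigma$, they also show that $\hat u-\hat u(p_i)$ has norm
$\lesssim(\sigma'/\sigma)^{1/2}=\eps^{1/12}$ on $\{\sigma'\leq\abs{\zeta_i}\leq2\sigma'\}$. Put
\[
u_j=\hat u-\sum_i\chi(\abs{\zeta_i}/\sigma')\bigl(\hat u-\hat u(p_i)\bigr).
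\]
This function is constant on each $\{\abs{\zeta_i}\leq\sigma'\}$. Together with the zero function on every
core, the $u_j$ therefore define an element $w''\in\cX$ with $\nm{w''}\lesssim1$, and $\cL w''=0$ on
$\{\abs{\zeta_i}\leq\sigma'\}$. Elsewhere $\eps^2/r^2\leq C\eps^{1/3}$, so Lemma~\ref{lem:estimates}(iii) gives
\[
\nm[\Big]{\cL w''-h'+\sum_j\lambda_j\beta_j}\lesssim\eps^{1/12}.
\]
The lemma follows with $Ph=w'+w''$ and $\cR h=\cL Ph-h+\sum_i\mu_i\eta_i+\sum_j\lambda_j\beta_j$.
\end{proof}

\begin{corollary}\label{cor:modulo}
For each $(t,q)\in\cK$ there is $w\in\cX$ with $\nm w\leq\eps^{5/4}$ such that
\begin{equation}\label{eq:modulo}
\cH(w)=\sum_i\mu_i\eta_i+\sum_j\lambda_j\beta_j
\end{equation}
for some real numbers $\mu_i,\lambda_j$. The element $w$ depends continuously on $(t,q)$ in $C^2$.
\end{corollary}

\begin{proof}
It suffices to take $w=Ph$, where
\begin{equation}\label{eq:fixed}
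h=-h_0-\cR h-\cQ(Ph).
\end{equation}
On the ball $\{\nm h\leq\eps^{13/10}\}$ the right-hand side has Lipschitz constant
$\lesssim\eps^{1/12}+\eps^{3/10}$, by Lemmata~\ref{lem:estimates} and~\ref{lem:inverse}. Hence
\eqref{eq:fixed} has a unique solution in this ball. It satisfies $\nm h\leq2\nm{h_0}\leq C\eps^{4/3}$, and
so $\nm w\leq\eps^{5/4}$.

For the continuity, keep the word fixed and identify the domains belonging to different parameters by a smooth
family of diffeomorphisms. The functions $G_{p_i}$, the cutoffs and the solution operators used in
Lemma~\ref{lem:inverse} vary continuously with the parameters. Along a convergent sequence of parameters, a
subsequence of the solutions $h$ converges in $C^{0,\alpha/2}$, and then $Ph$ converges in $C^{2,\alpha/2}$.
The limit solves \eqref{eq:fixed} for the limiting parameters and has norm at most $C\eps^{4/3}$. By
uniqueness, the whole sequence converges.
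\end{proof}

\section{Balancing and closing up}\label{sec:balancing}

We now consider the pieces given by Corollary~\ref{cor:modulo}. Our aim is to choose $(t,q)$ so that all
$\mu_i$ and $\lambda_j$ vanish and the pieces fit together in $M^\rho$. Let $Y$ be a vector field tangent to
$\partial M^\rho$ and let $\Omega$ be a compact surface orthogonal to $\partial M^\rho$. The first variation
formula reads
\begin{equation}\label{eq:firstvar}
\int_\Omega g(\vec H,Y)=\int_{\partial'\Omega}g(Y,\vec n)-\int_\Omega\dv_\Omega Y,
\end{equation}
where $\partial'\Omega$ is the part of the boundary not in $\partial M^\rho$ and $\vec n$ is the outward
conormal.

\paragraph{Horizontal forces.}
Let $Y=\ii z$ be the field which rotates each slice about its centre. Near $p_i$ it equals
$\partial/\partial\re\zeta$. Let $\Omega_i$ be the union of core $i$ and the parts
$\{\abs{\zeta_i}\leq\delta\}$ of the two adjacent sheets, translated so that they agree on the overlaps. Put
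\[
F_i=\int_{\Omega_i}g(\vec H,Y).
\]

\begin{lemma}[Force estimate]\label{lem:force}
Let $i$ be a neck in layer $j$ and in block $B$. Then $F_i=0$ if and only if $\mu_i=0$. Moreover
\[
F_i=\pm\pi\eps^2\sqrt{2\ell}\,\rho_j^{-5/2}\bigl(\partial_iE_B(t)+O(\ell^{-1/4})\bigr),
\]
with the plus sign for $B=\mathsf O$ and the minus sign otherwise.
\end{lemma}

\begin{proof}
Let $\nu_g$ be the unit normal of the perturbed core. By \eqref{eq:modulo},
\[
F_i=\mu_i\int_{K_i}\frac{g(\nu_g,Y)}{g(\nu_g,V)}\,\eta_i
=-\mu_i\Bigl(\iint\frac{\chi(\abs s)\sech s\cos^2\varphi}{\psi}\,ds\,d\varphi+o(1)\Bigr),
\]
which proves the first claim. For the second we evaluate the two terms in \eqref{eq:firstvar}.

\emph{Interior term.} The field $Y$ preserves $\abs{dz}^2$ and satisfies $Yf=-\im z$. Hence
\[
\dv_\Omega Y=-f\,\im z\,\abs{\nabla^\Omega\theta}^2 .
\]
This is bounded, so the core contributes $O(\eps^2)$. On each of the two ends, which is the graph of a function
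$U$ of the form $U_{j'}+u_{j'}$, we have
$\abs{\nabla^\Omega\theta}^2d\!\area=\abs{\nabla U}^2W^{-1}dA$. By \eqref{eq:expansion} and
$\nm w\leq\eps^{5/4}$,
\[
\frac{\abs{\nabla U}^2}W\,dA=\frac{\tau_i^2}{f_i^4\abs\zeta^2}
\Bigl(1+O\Bigl(r^{1/2}+\frac r\delta+\frac{\eps^2}{r^2}+\eps^{1/4}\Bigr)\Bigr)dA_\zeta,
\]
where $dA_\zeta$ is Lebesgue measure in $\zeta$. The integral over
$\{a_i\cosh2\leq\abs\zeta\leq\delta\}$ is $\pi\tau_i^2f_i^{-4}\ell+O(\eps^2\log\ell)$. Furthermore
$f\im z=f_i\sin\phi_i+O(r)$ and $\sin\phi_i=O(\ell^{-1/2})$. Adding both ends gives
\begin{equation}\label{eq:bulk}
-\int_{\Omega_i}\dv_\Omega Y=2\pi\eps^2\bar q_i^2\rho_j^{-3}\ell\sin\phi_i+O(\eps^2).
\end{equation}

\emph{Boundary term.} Consider the end on a sheet $j'$. Let $\mathbf n$ be the outward unit normal of the arc
$\{\abs\zeta=\delta\}$ in $\B^2$. The contribution of this end is
\[
\int_{\abs\zeta=\delta}\Bigl(W\,Y\cdot\mathbf n-\frac{f^2}W(Y\cdot\nabla U)(\mathbf n\cdot\nabla U)\Bigr).
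\]
Since $Y$ is divergence-free on $\B^2$ and tangent to $\partial\B^2$, we have $\int Y\cdot\mathbf n=0$. On the
arc, $\abs{\nabla U}\leq C\eps/\delta$ and $f=\rho_j+O(\delta)$. The contribution therefore equals
\begin{equation}\label{eq:quadratic}
\rho_j^2\int_{\abs\zeta=\delta}\Bigl(\tfrac12\abs{\nabla U}^2\,Y\cdot\mathbf n
-(Y\cdot\nabla U)(\mathbf n\cdot\nabla U)\Bigr)+O(\eps^2).
\end{equation}
This integral is conformally invariant, so we compute it in the $\zeta$-plane. By \eqref{eq:green}, on the arc
we have $\nabla U=\nabla U^0+O(\eps\delta^{-1/2})$, where
\[
U^0=\eps\rho_j^{-2}\sum_ke_{kj'}\bar q_k\log\abs{\zeta-(\phi_k-\phi_i)}
\]
and $k$ runs over the necks of $B$ attached to sheet $j'$. Replacing $U$ by $U^0$ changes
\eqref{eq:quadratic} by $O(\eps^2\delta^{-1/2})=O(\eps^2\ell^{1/4})$.

Write $U^0=A\log\abs\zeta+\tilde U$, where $\tilde U$ is harmonic near $0$ and even in $\im\zeta$. For $U^0$ the
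integrand is the normal component of a divergence-free field which is tangent to the real axis. We may thus shrink
the arc to the origin. The term quadratic in $A$ integrates to zero, and the limit is
$-\pi A\,(Y\tilde U)(0)$. Summing over both ends and using \eqref{eq:cik}, we find
\begin{equation}\label{eq:boundary}
\int_{\partial'\Omega_i}g(Y,\vec n)
=-\pi\eps^2\rho_j^{-2}\sum_{k\neq i}\frac{c_{ik}\bar q_i\bar q_k}{\phi_i-\phi_k}+O(\eps^2\ell^{1/4}).
\end{equation}

We have $\phi_i-\phi_k=(t_i-t_k)\sqrt{\rho_j/(2\ell)}$ and
$\sin\phi_i=\pm t_i\sqrt{\rho_j/(2\ell)}+O(\ell^{-3/2})$, with the plus sign at the outer equator. The sum of
\eqref{eq:bulk} and \eqref{eq:boundary} is therefore
\[
\pi\eps^2\sqrt{2\ell}\,\rho_j^{-5/2}
\Bigl(\pm\bar q_i^2t_i-\sum_{k\neq i}\frac{c_{ik}\bar q_i\bar q_k}{t_i-t_k}+O(\ell^{-1/4})\Bigr).
\]
For $B=\mathsf O$ the sum over $k$ is empty, so the claim follows from \eqref{eq:energy} in both cases.
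\end{proof}

\paragraph{Fluxes and gaps.}
Let $\Phi_i$ be the integral of $g(\partial_\theta,\vec n)$ over the curve $\{s=0\}$ of core $i$, where $\vec n$
points towards increasing $s$. For the Euclidean catenoid its value is $\pi a_if_i$. Hence
\begin{equation}\label{eq:flux}
\Phi_i=\pi\eps\bigl(q_i+O(\eps^{1/4})\bigr).
\end{equation}
Let $b_{ij}'$ be the value of the constant $b_{ij}+u_j-e_{ij}v_i$ on the overlap. Suppose that sheet $j$ is
translated in $\theta$ by $\Theta_j$. Then core $i$ agrees with it on the overlap exactly when the core is
translated by $\Theta_j+b_{ij}'$. A neck $i$ in layer $j$ thus fits to both of its sheets exactly when
$\Theta_{j+1}-\Theta_j$ equals the \emph{gap}
\begin{equation}\label{eq:gap}
d_i\coloneqq b_{ij}'-b_{i,j+1}'=2\eps\ell\rho_j^{-2}\bigl(q_i+O(\ell^{-1}\log\ell)\bigr),
\end{equation}
where we used \eqref{eq:heights}. Let $\Phi^j$ be the sum of the $\Phi_i$ and $d^j$ the mean of the $d_i$ over
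layer $j$.

\begin{lemma}\label{lem:closing}
There is $(t,q)\in\cK$ such that $\cH(w)=0$, all necks in layer $j$ have the same gap $d^j$, and
$\sum_jd^j=2\pi$.
\end{lemma}

\begin{proof}
For a neck $i$ in layer $j$ put
\[
\Psi_i=\frac1{\pi\eps}\Bigl(\Phi^j-\sum_{j'}\omega_{j'}\Phi^{j'}\Bigr)
+\Bigl(\frac1{2\pi}\sum_{j'}d^{j'}-1\Bigr)+\frac{m_j\rho_j^2}{2\eps\ell}(d_i-d^j).
\]
Let $Q_j$ be the sum of the $q_i$ over layer $j$, and let $\bar Q=\sum_j\omega_jQ_j$. By \eqref{eq:eps},
\eqref{eq:flux} and \eqref{eq:gap}, the three terms equal $Q_j-\bar Q$, $\bar Q-1$ and $m_jq_i-Q_j$, up to errors
$O(\ell^{-1}\log\ell)$. These errors are uniform in $N$ because the $\omega_j$ are positive with sum $1$. Thus
\[
\Psi_i=m_jq_i-1+O(\ell^{-1}\log\ell).
\]
Let $\hat F_i=\partial_iE_B(t)+O(\ell^{-1/4})$ be $F_i$ divided by the prefactor in Lemma~\ref{lem:force}. We
define a continuous map on $\cK$ by
\begin{equation}\label{eq:brouwer}
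q_i\mapsto q_i-\frac{\Psi_i}{m_j},\qquad
t_B\mapsto t_B-\bigl(D^2E_B(\bar t)\bigr)^{-1}\hat F_B,
\end{equation}
where the subscript $B$ collects the components belonging to one block of the word. The new $q_i$ is within
$C\ell^{-1}\log\ell$ of $\bar q_i$. By Lemma~\ref{lem:blocks} and Taylor's theorem, the new $t_i$ is within
$C(\ell^{-2/5}+\ell^{-1/4})$ of $\bar t_i$. So the map sends $\cK$ into itself, and by Brouwer's theorem it has a
fixed point. There all $F_i$ and $\Psi_i$ vanish, and in particular all $\mu_i$ vanish.

Averaging $\Psi_i=0$ over a layer shows that the first two terms of $\Psi_i$ add up to zero, and so $d_i=d^j$.
Averaging further over the layers with the weights $\omega_j$ gives $\sum_jd^j=2\pi$. It follows that $\Phi^j$
does not depend on $j$. Finally, apply \eqref{eq:firstvar} to the Killing field $\partial_\theta$ on the union of
sheet $j$ and the adjacent half-cores. Since the $\mu_i$ vanish, this gives $\lambda_j=\Phi^j-\Phi^{j-1}=0$.
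\end{proof}

\section{Topological control}\label{sec:topology}

Take parameters as in Lemma~\ref{lem:closing} and choose $\Theta_j\in\R/2\pi\Z$ with $\Theta_0=0$ and
$\Theta_{j+1}-\Theta_j=d^j$. The translated pieces form a compact connected $C^{2,\alpha}$ surface $\Sigma$ immersed
in $M^\rho$. It has zero mean curvature and is orthogonal to $\partial M^\rho$, so it is smooth by elliptic
regularity. We call $\Sigma$ \emph{the surface of the word}.

\begin{lemma}\label{lem:embedded}
The surface $\Sigma$ is properly embedded, and $\abs{\area(\Sigma)-N\pi}<1$.
\end{lemma}

\begin{proof}
Cut $\Sigma$ along the arcs $\{\abs{\zeta_i}=\sigma\}$ into \emph{neck parts} and \emph{sheet parts}. Sheet parts are
graphs. A neck part is embedded, because its core, dilated by $1/a_i$, is $C^2$-close to a fixed compact piece of a
half-catenoid, and its ends are graphs within distance $O(\eps^{5/4})$ of the ends of that catenoid. In all parts,
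interior points lie in $\{\abs z<1\}$.

The gaps are comparable to $\eps\ell$, and $\log\sigma=-\frac23\ell$. By \eqref{eq:heights} and \eqref{eq:gap}, up to
errors $O(\eps\log\ell)=o(\eps\ell)$,
\begin{equation}\label{eq:slabs}
\begin{aligned}
-\tfrac13d^{j-1}&\leq\theta-\Theta_j\leq\tfrac13d^j&&\text{on the part of sheet $j$},\\
\tfrac13d^j&\leq\theta-\Theta_j\leq\tfrac23d^j&&\text{on the neck parts of layer $j$}.
\end{aligned}
\end{equation}
Hence two parts can meet only if they are two necks of one layer, or a neck and an adjacent sheet. In the first case
their projections to $\B^2$ are disjoint. In the second case the projections, and hence the parts, meet only along the
cut. So $\Sigma$ is embedded.

A sheet part has area $\pi+O(\sigma^2+\eps^2\ell)$ and a neck part has area $O(\sigma^2)$. Since $N\leq C/\eps$, the
total area is $N\pi+O(\eps^{1/3})$.
\end{proof}

Topologically, $\Sigma$ consists of $N$ discs joined by one band for each neck. Each of the two boundary curves of a
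neck arrives on the lower sheet and leaves on the upper sheet on the same side of $p_i$.

\begin{lemma}\label{lem:type}
Suppose that the word contains $h$ blocks $\mathsf H$, $a$ blocks $\mathsf A$ and $c\in\{0,1\}$ blocks $\mathsf C$.
\begin{enumerate}[label={\normalfont(\roman*)},nosep]
\item If $N$ is even, $\Sigma$ is orientable of genus $h+c$ with $a+2-c$ boundary components.
\item If $N$ is odd, $\Sigma$ is nonorientable with $2h+c+1$ cross-caps and $a+1$ boundary components.
\item If $h=a=c=0$, the number of half-twists of $\Sigma$ is the number of blocks $\mathsf T_+$ minus the number of
blocks $\mathsf T_-$.
\end{enumerate}
\end{lemma}

\begin{proof}
The upward normal of a sheet continues through every neck to the downward normal of the next sheet. So $\Sigma$ is
orientable if and only if $N$ is even, and it becomes orientable when one $\mathsf O$-neck is removed. Counting discs and
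bands shows that its Euler characteristic is $-(2h+a+c)$. For (i) and (ii) it remains to count the boundary components.

Removing all $\mathsf O$-necks leaves one orientable surface for each of the other blocks. It has two marked boundary
arcs, where the $\mathsf O$-necks were attached. For $\mathsf I$ and $\mathsf T_\pm$ this surface is a disc. A layer of
two necks forms an annulus with its two sheets. One boundary component of this annulus, the \emph{short} one, runs between
the two necks on both sheets. The other, \emph{long} one passes the outer equator on both sheets. The chambers now give
the following.
\begin{itemize}[nosep]
\item For $\mathsf A$, both single necks are attached to the short component. We get an annulus with both marked arcs on
the same boundary component.
\item For $\mathsf C$, the lower marked arc lies on the long component and the single neck is attached to the short one.
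We get an annulus with the marked arcs on different components.
\item For $\mathsf H$, the necks $c_1,c_2$ and the sheet above them form a band. It joins the short and the long component
of the annulus of $b_1,b_2$. We get a surface with connected boundary.
\end{itemize}
Reattaching all but one of the $\mathsf O$-necks produces the boundary connected sum of these surfaces, which has $1+a+c$
boundary components. The two remaining marked arcs lie on the same component if $c=0$ and on different components if
$c=1$. If $c=1$, the last band merges two components. If $c=0$, it splits one component in two when $\Sigma$ is
orientable, and leaves their number unchanged otherwise. This proves (i) and (ii).

For (iii), orient the boundary curves of each neck upwards. Orient the two boundary arcs of each sheet from its lower neck
to its upper neck. This orients $\partial\Sigma$, and $\theta$ increases along it by $2\sum_jd^j=4\pi$. Let
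$\alpha_j\in(0,2\pi)$ be the anticlockwise angle from the lower to the upper neck of sheet $j$. The two arcs of this sheet
contribute $\alpha_j+(\alpha_j-2\pi)$ to the increment of $\arg z$, and the necks contribute nothing. Let $\vartheta_j$
denote $\phi_i-\phi_j^*$ for the neck $i$ of layer $j$. Then $\alpha_j-\pi=\vartheta_j-\vartheta_{j-1}$, except on the
middle sheet of a block $\mathsf T_\pm$, where $\alpha_j-\pi=\vartheta_j-\vartheta_{j-1}\pm\pi$. Summing over $j$ proves
(iii).
\end{proof}

\begin{remark}\label{rem:read}
The word can be read off from $\Sigma$. The field $\partial_\theta$ is transverse to the sheets, and on a core its normal
component is $C^1$-close to $f_i\tanh s$. So it is tangent to $\Sigma$ along exactly one short arc in each neck. These arcs
cut $\Sigma$ into $N$ discs, cyclically ordered by $\theta$. Each arc is close to one of the equators, and the arcs which
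bound a given disc near a given equator are ordered by $\arg z$. These data determine the word. Every isometry of $M^\rho$
maps $(z,\theta)$ to $(z,\theta_0\pm\theta)$ or $(\bar z,\theta_0\pm\theta)$. It therefore changes the data only by a cyclic
shift, possibly combined with a reversal of either order.
\end{remark}

\begin{proof}[Proof of Theorem~\ref{thm:twist}]
Write $N=n(2k+3)$ with $k\geq0$ and consider the word
\[
\bigl(\mathsf T_+\,\mathsf O\,(\mathsf I\,\mathsf O)^k\bigr)^n,
\]
labelled so that sheet $0$ is the middle sheet of a block $\mathsf T_+$. The word is preserved by the shift of the labels by
$N/n$. It is also preserved by the \emph{flip}, which sends sheet $j$ to sheet $-j$, sends each neck $i$ to the corresponding
neck $i'$, and acts on the parameters by $(t_{i'},q_{i'})=(-t_i,q_i)$. The energies $E_B$ and the point $(\bar t,\bar q)$ are
invariant under both operations. On $\cX$ the flip acts by
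\[
u_{-j}(z)=-u_j(\bar z),\qquad v_{i'}(s,\varphi)=v_i(-s,\pi-\varphi),
\]
and it acts on $\cY$ in the same way.

All choices in Section~\ref{sec:construction} commute with the shift and the flip. For the map $P$ this holds because
$\tilde v_0$ is the solution with zero Cauchy data at $s=0$, $\tilde v_1$ is the unique bounded solution vanishing at $s=0$, and
$\tilde v_2$ and $\hat u$ are unique. By uniqueness in \eqref{eq:fixed}, invariant parameters give an invariant $w$. The flip
preserves $\Phi_i$ and $d_i$ and changes the sign of $F_i$. Hence the map \eqref{eq:brouwer} preserves the compact convex set of
invariant parameters in $\cK$, and we may take its fixed point in this set. Let $\sol_{n,N}$ be the resulting surface.

The gaps $d^j$ have period $N/n$ and sum $2\pi$, so the shift is realised by $\theta\mapsto\theta+2\pi/n$. Since
$\Theta_{-j}=-\Theta_j$, the flip is realised by $(z,\theta)\mapsto(\bar z,-\theta)$. Thus $\sol_{n,N}$ is $\dih_n$-equivariant.
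As $N\equiv n$ modulo $2$, Lemmata~\ref{lem:embedded} and~\ref{lem:type} give embeddedness, (ii) and (iv).

We turn to (i). The two necks of sheet $0$ are at distance at least $c\ell^{-1/2}$ from the real axis, so $[-1,1]\subset D_0$.
The function $U_0+u_0$ is odd under $z\mapsto\bar z$, and hence $\xi_0\subset\sol_{n,N}$. The half-turn about $\xi_1$ sends sheet
$j$ to sheet $2k+3-j$. It therefore preserves the neck of layer $k+1$, on which it acts by
$(s,\varphi)\mapsto(-s,\pi-\varphi)$. The only fixed point on this neck is $(0,\pi/2)$. It lies on $\xi_1$, and the half-turn
acts on its tangent plane as $-\mathrm{id}$, so the intersection is orthogonal. By \eqref{eq:slabs}, no other part of the surface
meets the slice through this point. Equivariance now gives (i).

For (iii), an orientation-reversing isometry of $M^\rho$ changes the sign of the number of half-twists, so it does not preserve
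$\sol_{n,N}$. By Remark~\ref{rem:read}, a rotation $\theta\mapsto\theta+\theta_0$ which preserves $\sol_{n,N}$ permutes the $n$
blocks $\mathsf T_+$ cyclically, and it is the identity if it preserves one of them. So the symmetry group contains at most $n$
such rotations. Its order is then at most $2n$, and it equals $\dih_n$.

The last assertion of the theorem follows by applying Lemmata~\ref{lem:embedded} and~\ref{lem:type} to the word
$(\mathsf O\,\mathsf I)^{N/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:top}]
Slices are free boundary minimal discs. For the converse we recall the argument of \cite[Section~4]{Schulz}, which does not use
mean convexity. A free boundary minimal disc lifts to a compact surface $\Omega\subset\B^2\times\R$. Formula
\eqref{eq:firstvar} for the field $\theta\,\partial_\theta$ gives $\int_\Omega f^2\abs{\nabla^\Omega\theta}^2=0$, so $\theta$ is
constant on $\Omega$.

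Now let $S$ have $b\geq1$ boundary components and suppose that it is not a disc. We choose the numbers in Lemma~\ref{lem:type} as
follows.
\begin{itemize}[nosep]
\item If $S$ is orientable of genus $\gamma$ and $b\geq2$, take $(h,a,c)=(\gamma,b-2,0)$.
\item If $S$ is orientable of genus $\gamma\geq1$ and $b=1$, take $(h,a,c)=(\gamma-1,0,1)$.
\item If $S$ has $\gamma\geq1$ cross-caps, take $a=b-1$ and write $\gamma-1=2h+c$ with $c\in\{0,1\}$.
\end{itemize}
Choose a word with these numbers of blocks. By appending $\mathsf O\mathsf T_+$, which has three layers, we can arrange that its
number $N_1$ of layers is even if $S$ is orientable and odd otherwise.

Now append $k$ further strings, each equal to $\mathsf O\mathsf T_+\mathsf O\mathsf T_-$ or
$\mathsf O\mathsf T_-\mathsf O\mathsf T_+$. This gives $2^k$ words with $N=N_1+6k$ layers. For large $k$, their surfaces are
embedded, diffeomorphic to $S$, and of area less than $N\pi+1$. By Remark~\ref{rem:read}, at most $4N$ of these words yield
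surfaces in the same class under isometries of $M^\rho$. Given $A$, take the largest $k$ with $N\pi+1\leq A$. Since
$(\log2)/(6\pi)>1/30$, the number of classes is at least $2^k/(4N)\geq e^{A/30}$ when $A$ is large.
\end{proof}

\section{Remarks and open questions}

\begin{remark}\label{rem:area}
As expected in \cite[Section~6]{Schulz}, the area bound $2n\pi$ can hold only if $n$ is at least a fixed multiple of $\rho$. Let
$\rho\geq2$ and let $\Sigma\subset M^\rho$ be a connected free boundary minimal surface which is not a slice. Then $\Sigma$ meets
every slice. Otherwise it would lift to a compact surface in $\B^2\times\R$, and the argument used above for discs would apply.
Hence $\Sigma$ contains at least $c\rho$ points at mutual distance greater than $2$. The boundary $\partial M^\rho$ has a tubular
neighbourhood of width $1$. By the free boundary monotonicity formula \cite{GruterJost}, the area of $\Sigma$ in the unit ball
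about each of these points is therefore at least an absolute constant. Thus $\area(\Sigma)\geq c'\rho$ with an absolute constant
$c'>0$.
\end{remark}

Our threshold $N_0$ is not explicit, and all surfaces constructed here have large area. In particular, we do not claim that they
include the M\"obius bands with one or three half-twists seen in the simulations of \cite{Schulz}. It remains open to determine the
least area of a free boundary minimal surface in $M^\rho$ with given topology, or with a given number of half-twists. One may also
ask whether all embedded free boundary minimal annuli and M\"obius bands of large area in $M^\rho$ are disc stackings, or whether
long stackings can alternate with tightly wound helicoidal pieces.

\end{document}
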